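\documentclass[11pt,twoside]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\veps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Gradient graphs of viscosity solutions]{Gradient graphs of viscosity solutions of elliptic branches and the special Lagrangian potential equation}
\author{Claude}
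\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Comparison principles single out viscosity solutions of the special Lagrangian potential equation, but the gradient graph of such a solution need not be minimal. We prove that, in every dimension $N$ and for every constant phase, the gradient graph of a semi-convex $C^1$ solution is area minimizing. For $N \leq 4$ the $C^1$ condition is also necessary. Semi-convexity may be replaced by semi-convexity along a subspace together with semi-concavity along its orthogonal complement. In this class we prove the conjecture of Wang and Yuan: solutions in $C^{1,\alpha}$ with $\alpha > 1/3$ are analytic if $N \leq 4$. In higher dimensions they are analytic outside a closed set of dimension at most $N-5$, which is sharp. The results follow from a {\em jet approximation theorem}, which involves no equation and applies to any {\em proper elliptic branch} with continuous coefficients. It states that away from corners, almost every tangent plane of the gradient graph, vertical or not, is a limit of Hessians of test functions from above and from below.
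\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Our main result gives conditions under which a viscosity solution of the {\em special Lagrangian potential equation}
\begin{equation}\label{SLE}
G(D^2u) := \sum_{i=1}^N \arctan \lambda_i(D^2u) = h(x), \qquad x \in \Omega,
\end{equation}
describes a special Lagrangian submanifold. Here $\Omega \subset \R^N$ is a domain, $\lambda_i(A)$ are the eigenvalues of a symmetric matrix $A \in \cS(N)$, and the {\em phase} $h$ is continuous with values in $(-N\pi/2, N\pi/2)$. If $u$ is $C^2$ and $h \equiv \theta$ is constant, Harvey and Lawson \cite{HL82} showed that the {\em gradient graph}
$$
\Gamma_u = \{ (x, Du(x)) : \ x \in \Omega \} \subset \R^N \times \R^N = \C^N
$$
is calibrated by $\mathrm{Re}(e^{-i\theta} \Upsilon)$, where $\Upsilon := d(x_1 + ip_1) \wedge \cdots \wedge d(x_N + ip_N)$. One then says that $\Gamma_u$ is {\em special Lagrangian} with phase $\theta$, and such a graph is area minimizing. For viscosity solutions this can fail. Mooney and Savin \cite{MS24} found a semi-convex solution with a corner whose gradient graph is not minimal. We will show that corners are the only obstruction for semi-convex solutions.

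We call $u$ {\em semi-convex} if near each point $u + \frac{K}{2}|x|^2$ is convex for some $K$. In this case $\Gamma_u$ means the graph of the subdifferential. It is an $N$-dimensional Lipschitz submanifold, and we denote by $\Gamma_u^d$ the part lying over the points where $u$ is differentiable. More generally, we call $u$ {\em semi-saddle} if near each point there are an orthogonal splitting $\R^N = E' \oplus E''$ and a constant $K$ such that
\begin{equation}\label{saddle}
\mbox{$u + \frac{K}{2}|x|^2$ is convex along $E'$ \quad and \quad $u - \frac{K}{2}|x|^2$ is concave along $E''$.}
\end{equation}
This class contains the semi-convex and the semi-concave functions, and it allows Hessians which are unbounded from both sides.

\begin{thm}[Geometric regularity]\label{thm:main}
Let $u$ be a viscosity solution of \eqref{SLE} with constant phase $\theta$.
\begin{itemize}
\item[(i)] If $u$ is $C^1$ and semi-saddle, then $\Gamma_u$ is special Lagrangian with phase $\theta$, and hence area minimizing. It is a real analytic submanifold outside a closed set of Hausdorff dimension at most $N-5$, which is empty if $N \leq 4$.
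\item[(ii)] If $u$ is semi-convex, then the following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma_u$ is locally area minimizing;
\item[(b)] $\Gamma_u$ is special Lagrangian with phase $\theta$;
\item[(c)] $\cH^N(\Gamma_u \setminus \Gamma_u^d) = 0$.
\end{itemize}
If $N \leq 4$, they hold if and only if $u \in C^1(\Omega)$.
\end{itemize}
\end{thm}

\begin{thm}[Regularity above the exponent $1/3$]\label{thm:WY}
Let $u$ be a $C^1$ semi-saddle viscosity solution of \eqref{SLE} with constant phase. Suppose that, uniformly on compact subsets of $\Omega$,
\begin{equation}\label{little}
|Du(x) - Du(y)| = o(|x-y|^{1/3}) \quad \text{as } |x-y| \to 0,
\end{equation}
as is the case if $u \in C^{1,\alpha}$ with $\alpha > 1/3$. If $N \leq 4$, then $u$ is real analytic in $\Omega$. If $N \geq 5$, then $u$ is real analytic outside a closed set of Hausdorff dimension at most $N-5$.
\end{thm}

Both the exponent and the dimension in Theorem \ref{thm:WY} are sharp (see Remark \ref{rem:sharp}).

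\medskip

We now place these results in context. Harvey and Lawson \cite{HL09} proved comparison for \eqref{SLE} with any constant phase and solved the Dirichlet problem on suitably convex domains. Cirant and Payne \cite{CP21} proved comparison for all Hausdorff continuous proper elliptic maps. They deduced it for \eqref{SLE} when $h$ avoids the special values $(N-2k)\pi/2$; see also \cite{HL21}. For general continuous phases comparison fails, by Brustad \cite{Br22}, and so does uniqueness, by Bhattacharya and Ogden \cite{BO26}. For semi-convex solutions the theorem of \cite{CP21} still applies (see Remark \ref{rem:comparison}). What this theory leaves open is whether its solutions have the geometric meaning for which the equation was introduced.

The difficulty lies in the subcritical range $|\theta| < (N-2)\pi/2$, where the equation has no convexity. In dimension three, Nadirashvili and Vl\u{a}du\c{t} \cite{NV10} and Wang and Yuan \cite{WY13} constructed singular solutions of class $C^{1,1/3}$ whose gradient graphs are smooth. Wang and Yuan conjectured that any better H\"older exponent forces smoothness, at least for $N = 3$. For $N \geq 5$ this is false, since Bhattacharya, Orriols and Skorobogatova \cite{BOS26} found a singular $C^{1,1}$ solution. All of these examples, like that of \cite{MS24}, are semi-convex.

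On the positive side, Chen, Shankar and Yuan \cite{CSY23} proved that convex solutions are smooth. Mooney and Shankar \cite{MSh25} did so under a sharp lower bound on the Hessian which depends on the phase. The work closest to ours is that of Fan \cite{Fa26}. He proved that $\Gamma_u$ is minimizing if $u$ is semi-convex and belongs to $W^{2,k}$, where $k \in \{1, \ldots, N-2\}$ depends on the phase. For $N = 3,4$ he obtained the conjecture of Wang and Yuan under the same hypotheses. He also proposed $C^1$ regularity as the natural condition for minimality, and left open whether it suffices (see \cite[Problem 1.3]{Fa26} and the discussion after it). Theorem \ref{thm:main} shows that it does for semi-convex solutions. Theorems \ref{thm:main} and \ref{thm:WY} need no Sobolev hypothesis, and their $C^1$ statements need no one-sided bound on the full Hessian.

\medskip

The proofs rest on a fact about functions, with no equation involved. The lemmas of Jensen \cite{Je88} and Slodkowski \cite{Sl84}, which drive the comparison theory, relate test functions to the Hessian at Lebesgue almost every $x$. Geometry requires information at $\cH^N$-almost every point of $\Gamma_u$, and this is more than they give even if $u$ is $C^1$. For example, if $N = 1$ and $u'$ is the Cantor function, then a part of $\Gamma_u$ of positive length has vertical tangent. No test function touches $u$ from above there, so the definition of a subsolution says nothing directly about this part. The next theorem shows that nearby test functions nevertheless recover its tangent planes. We write $\gr A := \{(w, Aw) : w \in \R^N\}$.

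\begin{thm}[Jet approximation]\label{thm:jets}
Let $u$ be semi-convex, or $C^1$ and semi-saddle. For $\cH^N$-almost every $(x,p) \in \Gamma_u^d$ there are quadratic polynomials $\varphi_k^+$ and $\varphi_k^-$, touching $u$ locally from above at points $x_k^+$ and from below at points $x_k^-$ respectively, such that
$$
\big(x_k^\pm, D\varphi_k^\pm(x_k^\pm)\big) \to (x,p) \qquad \text{and} \qquad \gr D^2\varphi_k^\pm \to T_{(x,p)}\Gamma_u .
$$
\end{thm}

As a consequence, the gradient graph of such a solution of any proper elliptic branch satisfies the closure of the equation in the Lagrangian Grassmannian, almost everywhere on $\Gamma_u^d$ (see Theorem \ref{thm:branch}). The branch need not be convex, inverse convex or uniformly elliptic.

We now describe the proof of Theorem \ref{thm:jets}. After a Legendre transform, one has a convex function $W \in C^{1,1}$ and a set of positive measure on which $W$ is strictly convex while $D^2W$ is close to a degenerate matrix $Q$. One has to touch $W$ from below by a quadratic polynomial whose Hessian is close to $Q$ and {\em positive definite}. Taylor expansions on balls cannot do this, because the strict convexity is too weak to be seen on balls. We use the sections of $W$ instead, and there are two steps.

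First, we find small sections whose central part is almost filled by the given set (Lemma \ref{lem:density}). The covering theory of Caffarelli and Guti\'errez \cite{CG96} needs a doubling Monge-Amp\`ere measure, which we do not have. We borrow instead the idea behind Macbeath regions and economic cap coverings in convex geometry \cite{ELR70, BL88}: the central parts of sections of equal height always have an engulfing property. Second, we blow up along these sections. The limit is exactly quadratic along a family of parallel slices. The tangent planes along a single slice then give a global lower barrier, from which the test function is built (Proposition \ref{prop:blowup}). The semi-saddle case follows by a partial Legendre transform.

Theorems \ref{thm:main} and \ref{thm:WY} are deduced by the Lewy-Yuan rotation \cite{Yu02, CSY23}, along the lines of \cite{Fa26}. The new point is that the rotated potential solves the equation.

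Finally, we state what is not proved. We do not know how to remove the hypothesis \eqref{saddle}, so the conjecture of Wang and Yuan remains open for three-dimensional solutions which are not semi-saddle. For $N \geq 5$ we do not know whether condition (c) of Theorem \ref{thm:main} excludes corners altogether.

\section{Proper elliptic maps and gradient graphs}\label{sec:prelim}

Throughout, $|A|$ is the operator norm of a matrix, $|E|$ is the Lebesgue measure of a set, and $B_r$ is the open ball of radius $r$ about the origin. Touching from above or below is always meant locally. We use standard facts on convex functions from \cite{Ro70}.

\subsection{Proper elliptic maps and their harmonics}
We recall the framework of \cite{CP21}. A {\em proper elliptic map} assigns to each $x \in \Omega$ a closed, non-empty, proper subset $\Theta(x)$ of $\R \times \cS(N)$ which is invariant under adding pairs $(s,P)$ with $s \leq 0$ and $P \geq 0$. A continuous function $u$ is {\em $\Theta$-harmonic} if for each $x \in \Omega$ and each $C^2$ function $\varphi$
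\begin{equation}\label{harmonic}
\begin{array}{l}
\mbox{$\varphi$ touches $u$ from above at $x \ \ \Rightarrow \ \ (u(x), D^2\varphi(x)) \in \Theta(x)$,} \\[2pt]
\mbox{$\varphi$ touches $u$ from below at $x \ \ \Rightarrow \ \ (u(x), D^2\varphi(x)) \notin \Theta(x)^\circ$.}
\end{array}
\end{equation}
The map $\Theta$ defines a {\em branch} of an equation $F(x,u,D^2u) = 0$ if $F(x,\cdot,\cdot)$ vanishes on $\partial \Theta(x)$ for each $x$. The viscosity solutions of \eqref{SLE} are the $\Theta$-harmonics of
\begin{equation}\label{ThetaSL}
\Theta(x) := \{ (r,A) : \ G(A) \geq h(x) \}.
\end{equation}

\begin{rem}\label{rem:comparison}
Let $\Omega$ be bounded. Comparison holds for \eqref{SLE}, with any continuous phase, whenever the subsolution satisfies $D^2u \geq -KI$ in $\Omega$. Indeed, one may replace \eqref{ThetaSL} by $\Theta_K(x) := \{(r,A) \in \Theta(x) : A \geq -KI\}$. On a compact set one has $h \leq c < N\pi/2$. If $A \geq -KI$ and $G(A) < c$, then the least eigenvalue of $A$ lies in $[-K, \tan(c/N)]$, so $G(A + \eta I) - G(A)$ has a positive lower bound for each $\eta > 0$. Hence $\Theta_K$ is Hausdorff continuous and \cite[Theorem 1.1]{CP21} applies. We will not use this remark.
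\end{rem}

\subsection{Legendre charts}
We work in one of the following two cases:
\begin{itemize}
\item[(I)] $u$ is semi-convex;
\item[(II)] $u$ is $C^1$ and semi-saddle.
\end{itemize}
Fix a point of $\Omega$ and a splitting as in \eqref{saddle}, with $E' = \R^N$ in case (I). Write $x = (x',x'')$ and $Jx := (x',-x'')$. Choose a product of open balls $B = B' \times B''$ around the point, with $\overline{B} \subset \Omega$, and a constant $K > 0$ such that
\begin{equation}\label{defU}
U(x) := u(x) + \tfrac{K}{2}\, Jx \cdot x
\end{equation}
has the property that $U - \frac12 Jx \cdot x$ is convex in $x'$ and concave in $x''$ on $\overline{B}$.

\begin{lem}[Legendre charts]\label{lem:chart}
There are a connected open set $O \subset \R^N$ and a function $W \in C^{1,1}(O)$ such that $DW$ is $1$-Lipschitz and maps $O$ onto $B$, and
$$
\Psi(z) := \big( DW(z), \ z - KJ\,DW(z) \big)
$$
is a bi-Lipschitz map of $O$ onto $\Gamma_u \cap (B \times \R^N)$. In case {\rm (I)}, $W$ is the restriction of a convex function on $\R^N$ with $0 \leq D^2W \leq I$.
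\end{lem}

\begin{proof}
In case (I), set $W(z) := \max_{x \in \overline B} \, (x \cdot z - U(x))$ for $z \in \R^N$. Since $U$ is uniformly convex, the maximizer is unique, equals $DW(z)$, and is $1$-Lipschitz in $z$. For $x \in B$ one has $U(x) = \sup_z (x \cdot z - W(z))$ and
\begin{equation}\label{subdiff}
z \in \partial U(x) \ \ \Leftrightarrow \ \ DW(z) = x \ \ \Leftrightarrow \ \ z \text{ minimizes } y \mapsto W(y) - x \cdot y .
\end{equation}
Let $O := (DW)^{-1}(B) = \partial U(B)$. This set is open. It is connected because $B$ is connected and $\partial U$ is upper semicontinuous with non-empty compact convex values.

In case (II), convexity in $x'$ and concavity in $x''$ give, for $x,y \in B$,
$$
U(y',x'') - U(x',y'') \geq J\,DU(x) \cdot (y-x) + \tfrac12 |x-y|^2 .
$$
Adding the same inequality with $x$ and $y$ exchanged, we get
\begin{equation}\label{monotone}
J\big(DU(x) - DU(y)\big) \cdot (x-y) \geq |x-y|^2 .
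\end{equation}
Thus $DU$ is injective on $B$ with a $1$-Lipschitz inverse $X$. The set $O := DU(B)$ is connected, and it is open by invariance of domain. The function $W(z) := z \cdot X(z) - U(X(z))$ has $DW = X$.

In both cases, the inverse of $\Psi$ is $(x,p) \mapsto p + KJx$.
\end{proof}

By Rademacher's theorem, $DW$ is differentiable at almost every $z \in O$. At such a point $W$ has a second order Taylor expansion, and the tangent plane of $\Gamma_u$ at $\Psi(z)$ is $\Pi(D^2W(z))$, where
\begin{equation}\label{Pi}
\Pi(M) := \{ (Mw, \ w - KJMw) : \ w \in \R^N \}, \qquad M \in \cS(N).
\end{equation}
The map $\Pi$ is a homeomorphism onto an open subset of the Lagrangian Grassmannian. We put $O^d := \Psi^{-1}(\Gamma_u^d)$, so that $O^d = O$ in case (II). The cone
$$
\cK := \{ M \in \cS(N) : \ JMw \cdot w > 0 \ \text{ for all } w \neq 0 \}
$$
consists of the matrices which are positive definite on $E'$ and negative definite on $E''$. It is convex, its elements are invertible, and it is invariant under inversion. For $M \in \cK$ one has $\Pi(M) = \gr(M^{-1} - KJ)$. By monotonicity, $D^2W \in \overline{\cK}$ and hence $\det (J D^2W) \geq 0$ almost everywhere. We orient $\Gamma_u$ by the coordinates $Jz$. This is the orientation for which the projection onto $\Omega$ has non-negative Jacobian, so it does not depend on the chart.

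\begin{defn}\label{defn:test}
A matrix $M \in \cK$ is an {\em upper (lower) test matrix at $z \in O$} if the polynomial
$$
y \mapsto U(x) + z \cdot (y-x) + \tfrac12 M^{-1}(y-x) \cdot (y-x)
$$
touches $U$ from above (below) at $x = DW(z)$. In this case $M^{-1} - KJ$ is the Hessian of a polynomial which touches $u$ from above (below) at $x$.
\end{defn}

\begin{lem}\label{lem:test}
In case {\rm (I)}, let $z \in O$, let $M > 0$, and set
$$
q(w) := W(z+w) - W(z) - DW(z) \cdot w - \tfrac12 Mw \cdot w .
$$
If $q \geq 0$ near $0$, then $M$ is an upper test matrix at $z$. If $q \leq 0$ near $0$, then $M$ is a lower test matrix at $z$.
\end{lem}

\begin{proof}
With $x = DW(z)$ and $\xi$ small, one has
$$
U(x + \xi) - U(x) - z \cdot \xi = \sup_{w \in \R^N} \big( \xi \cdot w - \tfrac12 Mw \cdot w - q(w) \big).
$$
If $q \leq 0$ near $0$, the choice $w = M^{-1}\xi$ bounds this from below by $\frac12 M^{-1}\xi \cdot \xi$. Suppose instead that $q \geq 0$ on $\overline{B}_\delta$. The expression in parentheses is concave in $w$, vanishes at $w = 0$, and is negative on $\partial B_\delta$ when $\xi$ is small. So the supremum is attained in $B_\delta$, where it is at most $\frac12 M^{-1}\xi \cdot \xi$.
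\end{proof}

\section{A density lemma for sections of convex functions}\label{sec:sections}

In this section we are in case (I). For $z \in O$ and $\tau > 0$, the {\em section} of height $\tau$ at $z$ is
$$
S_\tau(z) := \{ y \in \R^N : \ W(y) - W(z) - DW(z) \cdot (y-z) \leq \tau \}.
$$
It is convex, and it is compact because $DW(z)$ lies in the open ball $B$. It contains the ball of radius $\sqrt{2\tau}$ about $z$ because $D^2W \leq I$. By John's lemma, for each section $S$ we can fix an affine map $T$ with
\begin{equation}\label{John}
\overline{B}_1 \subset T(S) \subset \overline{B}_N .
\end{equation}
We denote its linear part by $\dot T$, and we call $C := T^{-1}(B_{1/2})$ the {\em core} of $S$. The ball contained in $S$ gives
\begin{equation}\label{Tbound}
\sqrt{\tau}\, |\dot T| \leq N \qquad \text{and} \qquad |C| \geq (2N)^{-N} |B_{\sqrt{2\tau}}| .
\end{equation}
The point $z$ need not belong to the core of its own section.

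\begin{lem}[Engulfing]\label{lem:engulf}
Let $S$ and $S^*$ be sections of the same height whose cores intersect. Then $T(S^*) \subset \overline{B}_\Lambda$, where $T$ normalizes $S$ and $\Lambda := \frac12 + (2N+1)^2(N+1)$.
\end{lem}

\begin{proof}
Write $S = S_\tau(z) = \{f \geq 0\}$, where
$$
f(y) := \tau - W(y) + W(z) + DW(z) \cdot (y-z).
$$
Define $f^*$ and $T^*$ in the same way for $S^*$. The functions $f$ and $f^*$ are concave and at most $\tau$, and their difference is affine. Let $y$ belong to both cores and set $\kappa := 1/(2N+2)$. Since $|Ty| \leq 1/2$ and $|Tz| \leq N$, we can write $Ty = \kappa\, Tz + (1-\kappa)\zeta$ with $|\zeta| \leq 1$. Concavity then gives
\begin{equation}\label{depth}
f(y) \geq \kappa f(z) = \kappa \tau .
\end{equation}

Now let $y + \xi \in S^*$ and put $\omega := \xi/(2N+1)$. Then $|\dot T^* \omega| \leq 1/2$, so that $y \pm \omega \in S^*$. Hence
$$
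2f(y) - f(y+\omega) - f(y-\omega) = 2f^*(y) - f^*(y+\omega) - f^*(y-\omega) \leq 2\tau .
$$
For one choice of sign we therefore have $f(y \pm \omega) \geq f(y) - \tau$. By concavity and \eqref{depth},
$$
f(y \pm \kappa\omega) \geq f(y) - \kappa\tau \geq 0 .
$$
Thus $y \pm \kappa \omega \in S$, which gives $\kappa |\dot T \omega| \leq N + \frac12$. It follows that $|T(y+\xi)| \leq \Lambda$.
\end{proof}

The next lemma is the only place where differentiability of $u$ is used in case (I).

\begin{lem}[Density in cores]\label{lem:density}
Let $E \subset O^d$ be compact with $|E| > 0$, and let $\eta > 0$. Then there is a section $S_\tau(z)$ with $z \in E$, of diameter at most $\eta$, whose core $C$ satisfies
$$
|C \setminus E| \leq \eta\, |C| .
$$
\end{lem}

\begin{proof}
We first claim that $\delta(\tau) := \sup_{z \in E} \diam S_\tau(z)$ tends to $0$ with $\tau$. If not, by convexity of the sections there are $\tau_j \to 0$, $z_j \in E$ and $y_j \in S_{\tau_j}(z_j)$ with $|y_j - z_j|$ equal to a fixed positive number. In the limit we find $z \in E$ and $y \neq z$ which both minimize $W$ minus the linear function with gradient $DW(z)$. By \eqref{subdiff}, $u$ is not differentiable at $DW(z)$, which contradicts $z \in O^d$.

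Fix a small $\tau$ and let $E_\tau$ be the closed $\delta(\tau)$-neighborhood of $E$. All sections $S_\tau(z)$ with $z \in E$ lie in $E_\tau$. Among their cores choose a maximal disjoint family $C_1, \ldots, C_m$, which is finite by \eqref{Tbound}, and let $T_1, \ldots, T_m$ be the normalizing maps. Each $z \in E$ lies in $S_\tau(z)$, whose core meets some $C_i$. By Lemma \ref{lem:engulf} the sets $T_i^{-1}(\overline B_\Lambda)$ cover $E$. Therefore
$$
\sum_{i=1}^m |C_i| \geq (2\Lambda)^{-N} |E|, \qquad \text{while} \qquad \sum_{i=1}^m |C_i \setminus E| \leq |E_\tau \setminus E| .
$$
For some $i$ we thus have $|C_i \setminus E| / |C_i| \leq (2\Lambda)^N |E_\tau \setminus E| / |E|$. Since $E$ is compact, the right hand side tends to $0$ with $\tau$.
\end{proof}

\section{The jet approximation theorem}\label{sec:jets}

By \eqref{Pi} and Definition \ref{defn:test}, Theorem \ref{thm:jets} follows from its version in a Legendre chart.

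\begin{thm}[Jet approximation in a chart]\label{thm:chart}
In either case {\rm (I)} or {\rm (II)}, for almost every $z \in O^d$ there are points $z_k^\pm \to z$, upper test matrices $M_k^+$ at $z_k^+$ and lower test matrices $M_k^-$ at $z_k^-$ such that $M_k^\pm \to D^2W(z)$.
\end{thm}

\subsection{The semi-convex case}
The test functions are produced by the following result.

\begin{prop}[Blow-up along sections]\label{prop:blowup}
In case {\rm (I)}, let $S_{\tau_j}(z_j)$ be sections with cores $C_j$, and suppose that for some $Q \in \cS(N)$
\begin{equation}\label{meanQ}
\frac{1}{|C_j|} \int_{C_j} |D^2W - Q| \, dy \to 0 .
\end{equation}
Let $0 < \veps < 1/2$. Then for infinitely many $j$ there is a quadratic polynomial which touches $W$ from below at a point of $S_{3\tau_j}(z_j)$ and whose Hessian $M_j$ satisfies
$$
M_j > 0 \qquad \text{and} \qquad |M_j - Q| \leq (N^2+3)\,\veps .
$$
\end{prop}

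\begin{proof}
Note that $0 \leq Q \leq I$ by \eqref{meanQ}. We pass to subsequences without changing notation.

\vspace{1ex}
\noindent {\bf Step 1:} {\em The limit function is quadratic along a subspace.}
\vspace{1ex}

Let $T_j$ be the normalizing maps and set $L_j := \sqrt{\tau_j}\, \dot T_j$, so that $|L_j| \leq N$ by \eqref{Tbound}. Define convex functions on $\R^N$ by
$$
V_j(T_j y) := \frac{1}{\tau_j} \big( W(y) - W(z_j) - DW(z_j) \cdot (y - z_j) \big).
$$
They are non-negative, they vanish at $T_jz_j \in \overline B_N$, and $\overline B_1 \subset \{V_j \leq 1\} \subset \overline B_N$. If $V_j(\zeta) \leq 3$, then $V_j \leq 1$ at $\frac13 \zeta + \frac23 T_jz_j$, and so
\begin{equation}\label{level3}
\{ V_j \leq 3 \} \subset \overline B_{5N} .
\end{equation}
We may assume that $L_j \to L$ and that $V_j \to V$ locally uniformly in $B_1$, where $V$ is convex and $0 \leq V \leq 1$. The matrix $L$ may be singular.

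For each $w \in \R^N$, the second derivative of $V_j$ in the direction $L_jw$ at $T_jy$ equals $D^2W(y)w \cdot w$. By \eqref{meanQ}, this converges to the constant $Qw \cdot w$ in $L^1(B_{1/2})$. Hence
\begin{equation}\label{dirsecond}
\partial^2_{Lw} V = Qw \cdot w \quad \text{in the sense of distributions on } B_{1/2}.
\end{equation}
In particular, $Qw \cdot w$ depends only on $Lw$. So there is a symmetric operator $P \geq 0$ on $Y := L(\R^N)$ with $Q = L^T P L$. Write $\zeta = (\xi,\eta) \in Y^\perp \times Y$, where either factor may be trivial. By \eqref{dirsecond},
\begin{equation}\label{structure}
V(\xi,\eta) = \tfrac12 P\eta \cdot \eta + b(\xi) \cdot \eta + a(\xi) \qquad \text{for } |\xi|, |\eta| < 1/4 .
\end{equation}
The functions $a$ and $b$, with values in $\R$ and $Y$, are Lipschitz because $V$ is.

\vspace{1ex}
\noindent {\bf Step 2:} {\em A global lower bound from a single slice.}
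\vspace{1ex}

Fix $\xi_0$ with $|\xi_0| < 1/4$ at which $a$ and $b$ are differentiable. For each $\sigma \in Y$ with $|\sigma| \leq 1/8$, the function $V$ is differentiable at $(\xi_0,\sigma)$. By \eqref{structure}, its tangent plane there is
\begin{equation}\label{planes}
\ell_\sigma(\zeta) = \ell_0(\zeta) + \sigma \cdot Z(\zeta) - \tfrac12 P\sigma \cdot \sigma,
\end{equation}
where $\ell_0$ is the tangent plane at $\zeta^0 := (\xi_0,0)$ and $Z$ is the affine map
$$
Z(\xi,\eta) := P\eta + Db(\xi_0)(\xi - \xi_0) \in Y .
$$
Define a convex function on $Y$ by
$$
\rho(Z) := \max_{\sigma \in Y, \ |\sigma| \leq 1/8} \big( \sigma \cdot Z - \tfrac12 (P + \veps I)\sigma \cdot \sigma \big).
$$
It vanishes at $0$ and is positive elsewhere, and
\begin{equation}\label{rhoquad}
\rho(Z) = \tfrac12 (P+\veps I)^{-1} Z \cdot Z \qquad \text{for } |Z| \leq \veps/8 .
\end{equation}
Fix $\kappa > 0$ such that $\rho(Z) < \kappa$ implies $|Z| < \veps/8$.

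Gradients of convergent convex functions converge at each point where the limit is differentiable. So the tangent plane of $V_j$ at $(\xi_0,\sigma)$ converges to $\ell_\sigma$. This plane lies below $V_j$ on all of $\R^N$. Taking the supremum over $\sigma$ in \eqref{planes}, we obtain
\begin{equation}\label{liminf}
\liminf_{j \to \infty} V_j(\zeta_j) \geq \ell_0(\zeta) + \rho(Z(\zeta)) \qquad \text{whenever } \zeta_j \to \zeta \text{ in } \R^N .
\end{equation}

\vspace{1ex}
\noindent {\bf Step 3:} {\em An interior contact point.}
\vspace{1ex}

Choose $0 < s \leq \veps$ with $4s < \veps\kappa$ and set
$$
\psi(\zeta) := (1-s)\big[ \ell_0(\zeta) + (1-\veps)\rho(Z(\zeta)) \big] + \frac{s}{36N^2}\,|\zeta|^2 .
$$
Let $\zeta_j$ minimize $V_j - \psi$ on $\overline B_{6N}$. Since $Z(\zeta^0) = 0$ and $\ell_0(\zeta^0) = V(\zeta^0) \leq 1$, comparison with the value at $\zeta^0$ gives
$$
\limsup_{j \to \infty}\, (V_j - \psi)(\zeta_j) \leq s\,V(\zeta^0) \leq s .
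$$
We may therefore assume that $\zeta_j \to \zeta$ and $V_j(\zeta_j) \to m \in [0,\infty)$. Writing $m = sm + (1-s)m$ and applying \eqref{liminf} to the second term, we find
$$
s \geq m - \psi(\zeta) \geq sm + (1-s)\,\veps\, \rho(Z(\zeta)) - s .
$$
It follows that $m \leq 2$ and $\rho(Z(\zeta)) \leq 4s/\veps < \kappa$. Thus for large $j$ we have $V_j(\zeta_j) < 3$ and $|Z(\zeta_j)| < \veps/8$. By \eqref{level3}, $\zeta_j$ is an interior minimum point. By \eqref{rhoquad}, near $\zeta_j$ the function $\psi$ is a quadratic polynomial with Hessian
$$
H := (1-s)(1-\veps)\, \dot Z^T (P + \veps I)^{-1} \dot Z + \frac{s}{18N^2}\, I > 0,
$$
where $\dot Z$ is the linear part of $Z$.

\vspace{1ex}
\noindent {\bf Step 4:} {\em Return to the original variables.}
\vspace{1ex}

By Step 3, $W$ is touched from below at $T_j^{-1}\zeta_j \in S_{3\tau_j}(z_j)$ by a quadratic polynomial with Hessian $M_j := L_j^T H L_j$. This matrix is positive definite because $L_j$ is invertible. Since $L$ takes values in $Y$, we have $\dot Z L = PL$, and so
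$$
M_j \to L^T H L = (1-s)(1-\veps)\, Q_\veps + \frac{s}{18N^2} L^TL, \qquad Q_\veps := L^T P(P+\veps I)^{-1} P L .
$$
From $0 \leq P - P(P+\veps I)^{-1}P \leq \veps I$ and $|L| \leq N$ we get $0 \leq Q_\veps \leq Q \leq I$ and $|Q_\veps - Q| \leq N^2\veps$. Hence $|L^THL - Q| < (N^2+3)\veps$, and the claim holds for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chart} in case {\rm (I)}]
Let $X$ be the set of points of $O^d$ at which $DW$ is differentiable. Push Lebesgue measure on $X$ forward by the map $y \mapsto (y, D^2W(y))$. Almost every $z \in X$ is mapped into the support of the resulting measure. Fix such a point $z$ and put $Q := D^2W(z)$.

By Taylor's formula and Lemma \ref{lem:test}, $Q + k^{-1}I$ is a lower test matrix at $z$ for each $k$.

To find upper test matrices, note that for each $j$ the set
$$
\{ y \in X : \ |y - z| < 1/j, \ \ |D^2W(y) - Q| < 1/j \}
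$$
has positive measure. So it contains a compact set $E_j$ of positive measure. Lemma \ref{lem:density} gives a section $S_{\tau_j}(z_j)$ with $z_j \in E_j$, of diameter at most $1/j$, whose core satisfies $|C_j \setminus E_j| \leq |C_j|/j$. Since $|D^2W - Q| \leq 1$ almost everywhere, \eqref{meanQ} holds. By convexity, $S_{3\tau_j}(z_j)$ lies within distance $3/j$ of $z_j$, and hence within distance $4/j$ of $z$. Apply Proposition \ref{prop:blowup} with $\veps = 1/k$ and choose $j \geq k$. We obtain points $z_k^+ \to z$ at which $W$ is touched from below by polynomials with positive definite Hessians $M_k^+ \to Q$. For large $k$ these points lie in $O$, and Lemma \ref{lem:test} completes the proof.
\end{proof}

\subsection{The semi-saddle case}
Theorem \ref{thm:jets} is now known for semi-convex functions. We apply it to a partial Legendre transform of $U$.

\begin{proof}[Proof of Theorem \ref{thm:chart} in case {\rm (II)}]
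It is enough to find upper test matrices, since the lower ones are obtained by replacing $u$ and $J$ with $-u$ and $-J$. For $(x',q) \in B' \times E''$ define
$$
\wt U(x',q) := \max_{x'' \in \overline{B''}} \big( U(x',x'') + q \cdot x'' \big).
$$
This function is convex, being a maximum of convex functions of $(x',q)$. The maximizer $x''$ is unique by strict concavity, so $\wt U$ is $C^1$ with $D\wt U = (D_{x'}U(x',x''), x'')$. For $x \in B$ and $q = -D_{x''}U(x)$, the maximizer is $x''$. Hence the linear isometry
$$
R(x',x'';z',z'') := (x',-z'';z',x'')
$$
maps $\Gamma_U \cap (B \times \R^N)$ onto a relatively open subset of $\Gamma_{\wt U}$.

Apply Theorem \ref{thm:jets} to $\wt U$. For almost every $z \in O$ we obtain points $z_k \to z$ with the following property, where $x_k := DW(z_k)$ and $q_k := -z_k''$. The function $\wt U$ is touched from above at $(x_k',q_k)$ by a quadratic polynomial with Hessian $\wt A_k$, and
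\begin{equation}\label{convtilde}
\gr \wt A_k \to R\big( \{ (D^2W(z)w, w) : w \in \R^N \} \big).
\end{equation}
Since $\wt U$ is convex, $\wt A_k \geq 0$. Adding $k^{-1}I$ does not affect \eqref{convtilde}, so we may assume that
$$
\wt A_k = \begin{pmatrix} a & b \\ b^T & c \end{pmatrix} > 0,
$$
where we drop the index $k$ from the blocks. For small $\xi = (\xi',\xi'')$ and small $\omega \in E''$ we have
\begin{align*}
U(x_k + \xi) &\leq \wt U(x_k' + \xi', q_k + \omega) - (q_k + \omega) \cdot (x_k'' + \xi'') \\
&\leq U(x_k) + z_k \cdot \xi + \tfrac12 \wt A_k (\xi',\omega) \cdot (\xi',\omega) - \omega \cdot \xi'' .
\end{align*}
The choice $\omega = c^{-1}(\xi'' - b^T\xi')$ gives $U(x_k+\xi) \leq U(x_k) + z_k \cdot \xi + \frac12 A_k \xi \cdot \xi$, with
$$
A_k := \begin{pmatrix} a - bc^{-1}b^T & bc^{-1} \\ c^{-1}b^T & -c^{-1} \end{pmatrix} \in \cK .
$$
So $M_k^+ := A_k^{-1}$ is an upper test matrix at $z_k$. With $\omega$ as chosen, $A_k\xi = (a\xi' + b\omega, -\omega)$ and $\xi'' = b^T\xi' + c\,\omega$. This says that $R(\gr A_k) = \gr \wt A_k$. Since $\gr A_k = \{(M_k^+w, w) : w \in \R^N\}$, the convergence \eqref{convtilde} means that $M_k^+ \to D^2W(z)$.
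\end{proof}

\section{Gradient graphs for elliptic branches}\label{sec:branches}

Let $\Theta$ be a proper elliptic map. The only regularity we require is that
\begin{equation}\label{closed}
\mbox{$\{(x,r,A) : (r,A) \in \Theta(x)\}$ \ and \ $\{(x,r,A) : (r,A) \notin \Theta(x)^\circ\}$ \ are closed}
\end{equation}
in $\Omega \times \R \times \cS(N)$. This holds if $\Theta$ is Hausdorff continuous, since its Dirichlet dual is then Hausdorff continuous too \cite[Section 3]{CP21}. It also holds for \eqref{ThetaSL} with any continuous phase. Let $\mathcal{L}(N)$ be the Grassmannian of Lagrangian planes in $\R^N \times \R^N$, and let $\widehat{\partial\Theta}$ be the closure in $\Omega \times \R \times \mathcal{L}(N)$ of
$$
\{ (x,r,\gr A) : \ (r,A) \in \partial\Theta(x) \}.
$$

\begin{thm}[Geometric regularity: potential theoretic version]\label{thm:branch}
Let $\Theta$ be a proper elliptic map satisfying \eqref{closed}. Let $u$ be $\Theta$-harmonic and either semi-convex, or $C^1$ and semi-saddle. Then
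$$
\big( x, u(x), T_{(x,p)}\Gamma_u \big) \in \widehat{\partial\Theta} \qquad \text{for $\cH^N$-almost every } (x,p) \in \Gamma_u^d .
$$
\end{thm}

\begin{proof}
Work in a Legendre chart at a point $z$ as in Theorem \ref{thm:chart}, and put $x_k^\pm := DW(z_k^\pm)$. Let $(x_t,r_t,M_t)$, for $t \in [0,1]$, be the segment from $(x_k^+,u(x_k^+),M_k^+)$ to $(x_k^-,u(x_k^-),M_k^-)$. It lies in the convex set $B \times \R \times \cK$. Set $A_t := M_t^{-1} - KJ$. The two sets
$$
\{t : (r_t,A_t) \in \Theta(x_t)\} \qquad \text{and} \qquad \{t : (r_t,A_t) \notin \Theta(x_t)^\circ\}
$$
cover $[0,1]$. They are closed by \eqref{closed}, and they contain $0$ and $1$ respectively by \eqref{harmonic}. So they have a common point $t$, for which $(r_t,A_t) \in \partial\Theta(x_t)$. As $k \to \infty$, the triple $(x_t,r_t,\gr A_t) = (x_t,r_t,\Pi(M_t))$ converges to $(x,u(x),\Pi(D^2W(z)))$, where $x = DW(z)$.
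\end{proof}

Suppose now that $F(x,r,A)$ is a linear combination of the minors of $A$, of orders $0$ to $N$, with coefficients continuous in $(x,r)$. Equivalently, there is an $N$-form $\Phi(x,r)$ on $\R^N \times \R^N$, continuous in $(x,r)$, whose restriction to $\gr A$ is $F(x,r,A)\,dx$. Examples are the operators $\sum_k c_k(x,r)\sigma_k(A)$ and the perturbed Monge-Amp\`ere operators of \cite{CP21}. Equation \eqref{SLE} is a branch of the equation with $\Phi = \mathrm{Im}(e^{-ih(x)}\Upsilon)$.

\begin{cor}[Geometric regularity: PDE version]\label{cor:forms}
Let $\Theta$ satisfy \eqref{closed} and define a branch of such an equation $F = 0$. If $u$ is $\Theta$-harmonic, $C^1$ and semi-saddle, then
$$
\int_{\Gamma_u} \chi \, \Phi(x,u(x)) = 0 \qquad \text{for each } \chi \in C_c(\Omega \times \R^N).
$$
\end{cor}

\begin{proof}
The triples $(x,r,\Pi)$ such that $\Phi(x,r)$ vanishes on the plane $\Pi$ form a closed set. By the branch condition this set contains $\widehat{\partial\Theta}$. Apply Theorem \ref{thm:branch}, noting that $\Gamma_u^d = \Gamma_u$.
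\end{proof}

\begin{rem}
The restriction to $\Gamma_u^d$ in Theorems \ref{thm:jets} and \ref{thm:branch} cannot be dropped, by the example in \cite{MS24}. Also, Theorem \ref{thm:jets} includes convergence of the gradients, so the same proofs apply to constraint sets which depend on $Du$.
\end{rem}

\section{The special Lagrangian potential equation}\label{sec:SL}

\subsection{The phase of the gradient graph}
Fix a Legendre chart and let $\beta \in (0,\pi/2)$ satisfy $\cot\beta = K$. For $M \in \cS(N)$ set
$$
\overline{M} := KJ - (1+K^2)\,JMJ \qquad \text{and} \qquad g(M) := G(\overline M) + \beta \tr J .
$$
The function $g$ is continuous on all of $\cS(N)$. A direct computation with the unitary matrix $e^{-i\beta J} = \cos\beta\, I - i \sin\beta\, J$ gives
\begin{equation}\label{rotation}
e^{-i\beta J} \big( M + i(I - KJM) \big) = \sin\beta \, (I + i\overline M)\, J .
\end{equation}
Taking determinants, we see that $\det J \cdot \det(M + i(I-KJM))$ is a positive multiple of $e^{ig(M)}$. Its modulus is the area element of the parametrization \eqref{Pi} of the Lagrangian plane $\Pi(M)$. With our choice of orientation it follows that
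\begin{equation}\label{Upsilon}
\Upsilon|_{\Gamma_u} = e^{ig(D^2W(z))} \, d\mathrm{vol} \qquad \text{at } \Psi(z), \text{ for almost every } z \in O.
\end{equation}

For $M \in \cK$ we have $M + i(I-KJM) = (I + i(M^{-1} - KJ))M$, and $\det M$ has the sign of $\det J$. So $g(M)$ and $G(M^{-1} - KJ)$ agree modulo $2\pi$. Both vanish at $M = J/K$, and $\cK$ is connected. Therefore
\begin{equation}\label{gG}
g(M) = G(M^{-1} - KJ) \qquad \text{for } M \in \cK .
\end{equation}

\begin{prop}[The equation holds on the graph]\label{prop:phase}
Let $u$ be a viscosity solution of \eqref{SLE} with continuous phase $h$, in either case {\rm (I)} or {\rm (II)}. Then
$$
g(D^2W(z)) = h(DW(z)) \qquad \text{for almost every } z \in O^d .
$$
In particular, $\Upsilon|_{\Gamma_u} = e^{ih(x)} d\mathrm{vol}$ almost everywhere on $\Gamma_u^d$.
\end{prop}

\begin{proof}
By \eqref{gG}, the test matrices of Theorem \ref{thm:chart} satisfy
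$$
g(M_k^+) \geq h(DW(z_k^+)) \qquad \text{and} \qquad g(M_k^-) \leq h(DW(z_k^-)).
$$
Let $k \to \infty$ and use \eqref{Upsilon}.
\end{proof}

\subsection{Constant phases}
We need the following known result on solutions with bounded Hessian.

\begin{thm}[\cite{Yu02, NV13, BOS26}]\label{thm:C11}
Let $v$ be a $C^{1,1}$ function on an open subset of $\R^N$ such that $G(D^2v)$ is almost everywhere equal to a constant. Then $v$ is real analytic outside a relatively closed set of Hausdorff dimension at most $N-5$, which is empty if $N \leq 4$.
\end{thm}

This rests on the fact that homogeneous solutions of degree two, analytic away from the origin, are quadratic when $N \leq 4$ \cite{Yu02, NV13}. The case $N = 3,4$ is written out in \cite[Proposition 4.1]{Fa26}. The dimension bound follows by dimension reduction; see \cite{BOS26}, where it is also shown to be optimal.

\begin{lem}\label{lem:analytic}
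Suppose that in a Legendre chart
\begin{equation}\label{star}
g(D^2W) = \theta \quad \text{almost everywhere in } O .
\end{equation}
Then $W$ is real analytic outside a relatively closed set $\Sigma \subset O$ of Hausdorff dimension at most $N-5$, which is empty if $N \leq 4$. Moreover, $\det D^2W \neq 0$ almost everywhere in $O$.
\end{lem}

\begin{proof}
The rotated potential
$$
v(\bar x) := \tfrac{K}{2} J\bar x \cdot \bar x - W(J \bar x/\sin\beta)
$$
is $C^{1,1}$, and $D^2v = \overline{D^2W}$. By \eqref{star}, $G(D^2v) = \theta - \beta\tr J$ almost everywhere, so Theorem \ref{thm:C11} gives the first claim. The set $O \setminus \Sigma$ is connected, because $O$ is connected and $\cH^{N-1}(\Sigma) = 0$. The analytic function $\det D^2W$ does not vanish identically on it, by the area formula, since the Lipschitz map $DW$ has image $B$. Hence its zero set is null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
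(i) Here $O^d = O$, so \eqref{star} holds in every chart by Proposition \ref{prop:phase}. By \eqref{Upsilon}, the oriented Lipschitz submanifold $\Gamma_u$ is calibrated by $\mathrm{Re}(e^{-i\theta}\Upsilon)$, and so it is area minimizing \cite{HL82}. Its analyticity follows from Lemma \ref{lem:analytic}.

(ii) If (c) holds, then so does \eqref{star} in every chart, by Proposition \ref{prop:phase}. As in (i), this gives (b), and (b) gives (a).

Assume (a). By Almgren's theorem \cite{Al00}, an area minimizing integral current is a smooth minimal submanifold outside a closed set of codimension at least two. So in each chart $W$ is smooth on a connected open subset of $O$ of full measure. A connected minimal Lagrangian submanifold has constant phase \cite[Proposition III.2.17]{HL82}, and hence $g(D^2W)$ is constant on this subset. The set $O^d$ has positive measure, because its image under the Lipschitz map $DW$ has full measure in $B$. By Proposition \ref{prop:phase} the constant is $\theta$, so \eqref{star} holds.

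Next, \eqref{star} implies (c). Indeed, if $z \in O \setminus O^d$, then by \eqref{subdiff} the map $DW$ is constant on a segment containing $z$. Thus $\det D^2W(z) = 0$ whenever $D^2W(z)$ exists, and $O \setminus O^d$ is null by Lemma \ref{lem:analytic}. This proves the equivalence of (a), (b) and (c).

Clearly (c) holds if $u$ is $C^1$. Conversely, let $N \leq 4$ and assume (c), so that $W$ is analytic in $O$. Suppose that $\partial U(x)$ contains more than one point for some $x \in B$. This set is compact, convex and contained in $O$. It meets some line in a non-degenerate compact segment, on which $DW = x$. By analyticity, $DW = x$ on a longer segment of the same line, which contradicts \eqref{subdiff}. So $u$ is differentiable everywhere, and a differentiable semi-convex function is $C^1$.
\end{proof}

The exponent $1/3$ now comes from a Taylor expansion of the Legendre transform. The idea is due to Bhattacharya and Shankar \cite[Theorem 4.1]{BS24}, who used it for convex $W$. We take a symmetric difference, which avoids the need for convexity.

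\begin{proof}[Proof of Theorem \ref{thm:WY}]
As in the proof of Theorem \ref{thm:main}(i), Lemma \ref{lem:analytic} applies in every chart. Let $z \in O \setminus \Sigma$, and suppose that $D^2W(z)w = 0$ for a unit vector $w$. The points $x_t := DW(z+tw)$ depend analytically on $t$, and their derivative at $t = 0$ vanishes. The second order terms cancel in the difference $x_t - x_{-t}$, so
$$
|x_t - x_{-t}| = O(|t|^3), \qquad \text{while} \qquad DU(x_t) - DU(x_{-t}) = 2tw .
$$
Since $U$ differs from $u$ by a quadratic polynomial, this contradicts \eqref{little}.

Therefore $D^2W$ is invertible on $O \setminus \Sigma$. By the inverse function theorem, $u$ is analytic near each point of $DW(O \setminus \Sigma)$. The points of $B$ near which $u$ is not analytic form a relatively closed set contained in $DW(\Sigma)$. As $DW$ is Lipschitz, this set has dimension at most $N-5$, and it is empty if $N \leq 4$.
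\end{proof}

\begin{rem}\label{rem:sharp}
For $N = 3$ there are singular semi-convex solutions in $C^{1,1/3}$ \cite{NV10, WY13}. Adding a quadratic polynomial in further variables gives such solutions for each $N \geq 3$. So $o(|x-y|^{1/3})$ cannot be replaced by $O(|x-y|^{1/3})$ in \eqref{little}. The $C^{1,1}$ solution on $\R^5$ of \cite{BOS26} is singular at the origin. Extended trivially to $\R^N$, it shows that the bound $N-5$ is attained in both Theorem \ref{thm:main} and Theorem \ref{thm:WY}.
\end{rem}

We end by noting that $C^1$ regularity improves itself. In particular, for $N = 3$ the hypothesis $u \in W^{2,1}$ of \cite{Fa26} holds automatically for semi-convex $C^1$ solutions.

\begin{cor}\label{cor:improve}
Let $u$ be a $C^1$ semi-saddle viscosity solution of \eqref{SLE} with constant phase. Then $u \in W^{2,1}_{\rm loc}(\Omega)$. If $N \leq 4$, then near each point $u \in C^{1,\alpha}$ for some $\alpha > 0$.
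\end{cor}

\begin{proof}
In a chart, $DW$ is a Lipschitz homeomorphism of $O$ onto $B$ with inverse $DU$. Let $\chi \in C_c^\infty(B)$. We change variables and use that the cofactor matrix of a Lipschitz map is divergence free. This gives
\begin{align*}
\int_B \partial_i U \, \partial_j\chi \, dx &= \det J \int_O z_i \, (\partial_j\chi)(DW) \det D^2W \, dz \\
&= -\det J \int_O \chi(DW) \, (\cof D^2W)_{ij} \, dz .
\end{align*}
So $\partial_{ij}U$ is the image under $DW$ of a measure with bounded density. By Lemma \ref{lem:analytic} and the area formula, preimages of null sets under $DW$ are null. Hence $\partial_{ij}U$ is absolutely continuous.

If $N \leq 4$, then $DW$ is analytic and injective. On any closed ball contained in $O$, the \L ojasiewicz inequality gives constants $c, m > 0$ with $|DW(z) - DW(y)| \geq c\,|z-y|^m$. Thus $DU$ is locally H\"older continuous.
\end{proof}

\end{document}
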